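\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{A}}
\newcommand{\SSS}{\mathrm{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RR}{\mathcal{R}}

\begin{document}

\title[Conjugacy classes of the same size]{Large finite groups have many conjugacy classes of the same size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $m$ only finitely many finite groups have at most $m$ conjugacy classes of each size. This confirms a conjecture stated by Nguyen, which was known for solvable groups, for simple groups and for $m=1$. We also bound the orders of the cyclic composition factors of a finite group in terms of the largest degree of the field of values of a conjugacy class, or of an irreducible character. This extends the finiteness assertion in Thompson's theorem on rational groups.
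\end{abstract}
\maketitle

\section{Introduction}

Write $k(G)$ for the number of conjugacy classes of a finite group $G$, and $m(G)$ for the largest number of these classes having a common size. By a theorem of Landau \cite{Landau} from 1903, $|G|$ is bounded in terms of $k(G)$. It is natural to ask whether the smaller invariant $m(G)$ suffices. For $m(G)=1$ the expected answer was Markel's $\SSS_3$-conjecture \cite{Markel} of 1973, according to which $G$ is trivial or $\SSS_3$. This was established for solvable groups by Zhang \cite{Zhang} and by Kn\"orr, Lempken and Thielcke \cite{KLT}, and for all groups in a recent preprint of Damele \cite{Damele}.

Jaikin-Zapirain \cite{JZ05} showed in 2005 that the order of a solvable group $G$ is bounded in terms of $m(G)$. The analogous statement for character degrees holds for all finite groups, by work of Moret\'o \cite{Moreto07} and Craven \cite{Craven}. Nguyen \cite[Conjecture B]{Nguyen} then stated the general case for class sizes as a conjecture. He proved it for simple groups, and he bounded $|G|$ under the stronger hypothesis that $m(G/N)$ is bounded for every normal subgroup $N$. Our first result is the full conjecture.

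\begin{thm}\label{thm1}
For every positive integer $m$ there are only finitely many finite groups $G$, up to isomorphism, with $m(G)\le m$.
\end{thm}

In a non-abelian group the central classes need not be counted.

\begin{cor}\label{cor}
For every positive integer $m$ there are only finitely many non-abelian finite groups with at most $m$ non-central conjugacy classes of each size.
\end{cor}

Galois conjugate classes have the same size, and so Theorem \ref{thm1} leads to questions about the field $\Q(G)$ generated by the character values of $G$. Much is known when $\Q(G)=\Q$. Gow \cite{Gow} showed that a solvable group with this property is a $\{2,3,5\}$-group. Without solvability, Feit and Seitz \cite{FS} found the possible non-abelian composition factors, and Thompson \cite{Thompson} proved that the cyclic ones have order at most $11$. Guo, Liu and Xiong \cite{GLX} have lately replaced $11$ by $5$.

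Suppose only that the field of values of each class, or of each irreducible character, has bounded degree over $\Q$. Solvable groups of this kind were studied by Chillag and Dolfi \cite{CD} and by Tent \cite{Tent}, using methods of Farias e Soares \cite{Farias}. For the non-abelian composition factors see Trefethen \cite{Trefethen} and Moret\'o \cite{Moreto21}. It has been conjectured that the cyclic composition factors have bounded order; see the discussion following \cite[Question 2]{Souza}. Our second result proves this under a weaker hypothesis.

\begin{thm}\label{thm2}
For every positive integer $e$ there is a number $f(e)$ with the following property. If $G$ is a finite group and $\Gal(\Q(G)/\Q)$ has exponent dividing $e$, then every composition factor of $G$ is alternating or has order at most $f(e)$.
\end{thm}

If the fields of values of all classes, or of all irreducible characters, have degree at most $a$, then Theorem \ref{thm2} applies with $e=a!$, because $\Q(G)$ is their compositum. The symmetric groups show that alternating factors must be allowed. Both theorems depend on the classification of finite simple groups. We do not attempt to make the bounds explicit, and we use no result of \cite{Damele} or \cite{GLX}.

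The idea behind Theorem \ref{thm1} comes from Baumeister, Mar\'oti and Tong-Viet \cite{BMT}, who build on Pyber \cite{Pyber}. If $R$ is the solvable radical of $G$, then $k(G/R)$ grows faster than any power of $\log|G/R|$. We have no direct control of $m(G/R)$. However, once $m(G)$ and the prime divisors of $|G|$ are bounded, we can bound $k(G/R)$ from above by a power of $\log|G/R|$.

In Section \ref{sec:sizes} we make this comparison and deduce Theorem \ref{thm1} and Corollary \ref{cor} from Theorem \ref{thm2}. The remaining sections do not depend on it. Section \ref{sec:nonabelian} deals with the non-abelian factors in Theorem \ref{thm2}, Section \ref{sec:linear} contains estimates for linear groups, and these are applied to the cyclic factors in Section \ref{sec:cyclic}. All groups other than algebraic groups are finite, $|x|$ is the order of an element $x$, and $\log$ means $\log_2$.

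\section{Class sizes}\label{sec:sizes}

Let $\RR_e$ be the class of groups $G$ for which $\Gal(\Q(G)/\Q)$ has exponent dividing $e$. It is closed under taking quotients. The Galois automorphism which raises $|G|$-th roots of unity to their $t$-th powers sends $\chi(x)$ to $\chi(x^t)$, and every unit modulo $|x|$ lifts to a unit modulo $|G|$. Hence $G\in\RR_e$ if and only if
\begin{equation}\label{eq:Re}
x^{t^e}\text{ is conjugate to }x\text{ for all }x\in G\text{ and all }t\text{ prime to }|x|.
\end{equation}

\begin{lem}\label{lem:galois}
If $m(G)\le m$, then $G\in\RR_{m!}$.
\end{lem}

\begin{proof}
The units modulo $|G|$ act on the classes of $G$ by taking powers, and they preserve class sizes. So every orbit has length at most $m$, and $m!$-th powers act trivially.
\end{proof}

The lower bound that we need is \cite[Theorem 2.1]{BMT} with $\epsilon=1$.

\begin{lem}\label{lem:BMT}
There is an absolute constant $\delta>0$ such that $\log k(X)>\delta(\log|X|)^{1/4}$ whenever $X\ne1$ has no non-trivial solvable normal subgroup.
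\end{lem}

For the upper bound we show that few elements have large centralizers. Sums of reciprocals of centralizer orders go back to Landau, and in the case $m(G)=1$ they are compared with probabilities in quotient groups in \cite[Lemmas 6 and 7]{Damele}. We estimate them by Rankin's method.

\begin{lem}\label{lem:tail}
There is an absolute constant $c_1\ge1$ with the following property. Let $y\ge4$ and $z\ge1$, and suppose that no prime divisor of $|G|$ exceeds $y$. Then the proportion of elements $x\in G$ with $|C_G(x)|\ge z$ is at most
\[c_1\,m(G)\,(\log y)^4\,z^{-1/\log y}.\]
\end{lem}

\begin{proof}
Put $\theta=1/\log y\le1/2$. A class with centralizer order $a$ contains a proportion $1/a$ of the elements of $G$. So the proportion in question is at most $m(G)$ times
\[\sum_{a\mid|G|,\ a\ge z}\frac1a\ \le\ z^{-\theta}\sum_{a\mid |G|}a^{\theta-1}\ \le\ z^{-\theta}\prod_{r\le y}(1-r^{\theta-1})^{-1},\]
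where $r$ runs over primes. Here $r^{\theta-1}\le\min\{2^{-1/2},2/r\}$, and $(1-u)^{-1}\le\exp(2u)$ for $0\le u\le2^{-1/2}$. The product is therefore at most $\exp(4\sum_{r\le y}1/r)$, which is $O((\log y)^4)$ by Mertens' theorem.
\end{proof}

\begin{lem}\label{lem:quotient}
Let $y\ge4$. Suppose that $m(G)\le m$ and that no prime divisor of $|G|$ exceeds $y$. Then for every normal subgroup $N$ of $G$ we have
\[k(G/N)\le c(m,y)\,(1+\log|G/N|)^y,\]
where $c(m,y)$ depends only on $m$ and $y$.
\end{lem}

\begin{proof}
Take $z=(2c_1m(\log y)^4|G/N|)^{\log y}$. By Lemma \ref{lem:tail}, fewer than $|N|$ elements of $G$ have a centralizer of order at least $z$. So every coset of $N$ contains an element whose centralizer has order less than $z$. At most $(1+\log z)^y$ positive integers less than $z$ have all their prime divisors at most $y$, and each is the centralizer order of at most $m$ classes of $G$. Thus $k(G/N)\le m(1+\log z)^y$.
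\end{proof}

Large alternating composition factors force most centralizers to be large. The reduction to a single simple factor in the next proof also appears in \cite[Lemma 16]{Damele}.

\begin{lem}\label{lem:orders}
If $n$ is larger than an absolute constant and $\Alt_n$ is a composition factor of $G$, then at least half of the elements of $G$ have order at least $n^{(\log n)/4}$.
\end{lem}

\begin{proof}
Erd\H os and Tur\'an \cite{ET} proved that, for each $\epsilon>0$, the proportion of elements of $\SSS_n$ of order at least $\exp((1/2-\epsilon)(\ln n)^2)$ tends to $1$. Since $1/(4\ln2)<1/2$, it follows that for large $n$ at least half of the elements in either coset of $\Alt_n$ in $\SSS_n$ have order at least $n^{(\log n)/4}$.

We may replace $G$ by a quotient, and so assume that $T\cong\Alt_n$ is a direct factor of a minimal normal subgroup. Fix $x\in G$ and let $j\ge1$ be least such that $x^j$ normalizes $T$. For $a\in T$ we have
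\[(ax)^j=a\,(xax^{-1})\cdots(x^{j-1}ax^{1-j})\,x^j.\]
The terms in parentheses on the right lie in other simple factors, so $(ax)^j$ induces the same automorphism of $T$ as $ax^j$. As $a$ runs over $T$, this automorphism runs over a coset of $\Alt_n$ in $\Aut(T)=\SSS_n$, and its order divides $|ax|$. So at least half of the elements of each coset $Tx$ have the required order.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Let $m(G)\le m$. In this proof `bounded' means bounded in terms of $m$. By Lemma \ref{lem:galois} and Theorem \ref{thm2}, the composition factors of $G$ are alternating or of order at most $f(m!)$.

Let $n$ be the largest degree of an alternating composition factor, if there is one. Suppose that $n\ge f(m!)$ and that $n$ is large enough for Lemma \ref{lem:orders}. Then no prime divisor of $|G|$ exceeds $n$. As $|C_G(x)|\ge|x|$, Lemma \ref{lem:tail} with $y=n$ and $z=n^{(\log n)/4}$ gives
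\[1/2\le c_1m(\log n)^4n^{-1/4}.\]
So $n$ is bounded. Hence there is $y\ge4$, depending only on $m$, such that no prime divisor of $|G|$ exceeds $y$.

Let $R$ be the solvable radical of $G$. If $R\ne G$, then Lemmas \ref{lem:BMT} and \ref{lem:quotient} yield
\[\delta(\log|G/R|)^{1/4}<\log k(G/R)\le\log c(m,y)+y\log(1+\log|G/R|).\]
Therefore $|G/R|$ is bounded.

We finish as in the proof of \cite[Theorem D]{Nguyen}. A class of $R$ of size $a$ lies in a class of $G$ which is a union of $j$ classes of $R$ and has size $ja$, for some $j\le|G/R|$. So $m(R)\le m|G/R|^2$. By \cite{JZ05} the order of the solvable group $R$ is bounded in terms of $m(R)$, and hence $|G|$ is bounded.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Let $G$ be such a group and put $Z=Z(G)$. If a prime $q$ divides $|G/Z|$, choose a non-central $q$-element $x$. The elements $xz$, with $z$ a $q'$-element of $Z$, have the same centralizer and are pairwise non-conjugate. So $|Z|_{q'}\le m$. If two primes divide $|G/Z|$, we obtain $|Z|\le m^2$. Then $m(G)\le m^2$ and Theorem \ref{thm1} applies.

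Otherwise $|G/Z|$ is a prime power. All class sizes divide it, so $G$ has at most $m\log|G/Z|$ non-central classes and $k(G/Z)\le1+m\log|G/Z|$. By \cite{JZ11}, the ratio $k(P)/\log|P|$ tends to infinity with $|P|$ for nilpotent groups $P$. Thus $|G/Z|$ is bounded in terms of $m$. So is $|G|$, since $|G|/2\le|G\setminus Z|\le m|G/Z|\log|G/Z|$.
\end{proof}

\section{Non-abelian composition factors}\label{sec:nonabelian}

We now begin the proof of Theorem \ref{thm2}. From here on $e$ is fixed, and $c_2,c_3,\dots$ are positive constants depending at most on $e$. Let $\rho(a)$ be the number of $e$-th powers in the group of units modulo $a$.

\begin{lem}\label{lem:rho}
There is $c_2$ such that $\rho(a)\ge c_2\sqrt a$ for all $a\ge1$.
\end{lem}

\begin{proof}
If $a$ is a prime power, there are at least $a/2$ units modulo $a$, and at most $2e$ of them satisfy $t^e=1$. So $\rho(a)\ge a/(4e)\ge\sqrt a$ for all but finitely many prime powers $a$. The lemma follows because $\rho$ is multiplicative.
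\end{proof}

The next lemma is essentially known; compare \cite{FS,Trefethen} and \cite[Lemma 2.1]{Nguyen}. We give a proof since our hypothesis is slightly different. The standard facts on groups of Lie type which it uses can be found in \cite{MT}.

\begin{lem}\label{lem:lie}
If $G\in\RR_e$ and $T$ is a non-abelian composition factor of $G$ which is not alternating, then $|T|$ is bounded in terms of $e$.
\end{lem}

\begin{proof}
We may assume that $T$ is a direct factor of a minimal normal subgroup of $G$. For $x\in T$ let $\nu(x)=|N_T(\langle x\rangle):C_T(x)|$, the number of powers of $x$ which are $T$-conjugate to $x$. If $x\ne1$, an element of $G$ conjugating $x$ to one of its powers normalizes $T$. So \eqref{eq:Re} gives
\begin{equation}\label{eq:lie}
c_2\sqrt{|x|}\le\rho(|x|)\le\nu(x)\,|\Out(T)|.
\end{equation}

Discarding finitely many groups, we have $T=\mathbf G^F/Z$, where $\mathbf G$ is a simply connected simple algebraic group of rank $l$, $F$ is a Steinberg endomorphism and $Z=Z(\mathbf G)^F$. Let $\mathbf S$ be an $F$-stable maximal torus, and let $q$ be the common absolute value of the eigenvalues of $F$ on its character group. Then $|Z|\le l+1$ and $|\Out(T)|\le6(l+1)\log q$.

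(i) Assume that $l\le8$. The abelian group $\mathbf S^F$ is generated by $l$ elements and has order at least $(q-1)^l$. So it contains an element $\hat x$ whose image $x\in T$ has order at least $(q-1)/9$. If $x^t$ is $T$-conjugate to $x$, then some element of $\hat x^tZ\subseteq\mathbf S$ is conjugate to $\hat x$. Elements of $\mathbf S$ which are conjugate in $\mathbf G$ are conjugate under the Weyl group. Hence $\nu(x)$ is at most the order of the Weyl group, and \eqref{eq:lie} bounds $q$.

(ii) Assume that $l>8$. Then $T=X/Z(X)$, where $X$ is a quasisimple classical group whose natural module has dimension at most $2l+1$, and $Z(X)$ consists of at most $l+1$ scalars. Put $j=\lfloor l/2\rfloor$. The group $X$ contains $\SL_j(q)$, acting naturally on a subspace of dimension $j$. So it contains an element $\hat x$ of order $(q^j-1)/(q-1)$ with an eigenvalue $\omega$ of the same order. Its image $x\in T$ has order at least $q^{j-1}/(l+1)$. If $x^t$ is $T$-conjugate to $x$, then $\omega^t$ is the product of an eigenvalue of $\hat x$ and a scalar in $Z(X)$. Since $\omega^t$ determines $x^t$, we get $\nu(x)\le(2l+1)(l+1)$. Now \eqref{eq:lie} bounds both $q$ and $l$.
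\end{proof}

\section{Linear groups}\label{sec:linear}

In this section $p$ is a prime and $V$ is an $\F_p$-space of finite dimension $d\ge1$. None of the constants depends on $p$. We first treat solvable subgroups and abelian composition factors.

\begin{lem}\label{lem:solvable}
There is $c_3$ such that the following hold whenever $H\le\GL(V)$ and $H\in\RR_e$.
\begin{enumerate}
\item[$(i)$] Every solvable $p'$-subgroup $S$ of $H$ satisfies $\log|S|\le c_3\dim[V,S]$.
\item[$(ii)$] Let $a(H)$ be the product of the orders of the abelian factors in a composition series of $H$. If $p\nmid a(H)$, then $\log a(H)\le c_3d$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $S\ne1$. We have $V=[V,S]\oplus C_V(S)$. So the Brauer character $\chi$ of $S$ on $[V,S]$ is a faithful ordinary character, and it differs from the Brauer character of $V$ by a constant. By \eqref{eq:Re}, $\chi(x^{t^e})=\chi(x)$ for $x\in S$ and $t$ prime to $|S|$.

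By Dornhoff's theorem \cite{Dornhoff}, a finite solvable subgroup of $\GL_n(\mathbb C)$ has an abelian normal subgroup of index at most $9^n$. Let $A$ be such a subgroup of $S$, with $n=\chi(1)$. The maps $\mu\mapsto\mu^{t^e}$ permute the linear constituents of $\chi_A$. Characters in one orbit have the same kernel, and the orbit of a character of order $a$ has length $\rho(a)$. If $a_1,\dots,a_k$ are the orders of orbit representatives, then $|A|\le a_1\cdots a_k$. By Lemma \ref{lem:rho},
\[\log|A|\le\sum_i2\sqrt{a_i}\le\frac2{c_2}\sum_i\rho(a_i)\le\frac{2}{c_2}\chi(1).\]
So we may take $c_3=\log9+2/c_2$.

(ii) We recall the well-known fact that every group $X$ has a solvable subgroup of order divisible by $a(X)$. Let $N$ be a minimal normal subgroup of $X$. If $N$ is abelian, apply induction to $X/N$ and take the preimage. If not, let $P\ne1$ be a Sylow subgroup of $N$. Then $N_X(P)<X$ and $X=NN_X(P)$, so $a(X)$ divides $a(N_X(P))$ and induction applies again. Now apply (i) to a Hall $p'$-subgroup of such a subgroup of $H$.
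\end{proof}

The following is a crude form of the standard description of primitive linear groups. As usual, $E(H)$ is the product of the components of $H$, and $F^*(H)=F(H)E(H)$.

\begin{lem}\label{lem:primitive}
Let $H\le\GL(V)$ be irreducible and primitive. Then $H$ has a normal subgroup $K\ge E(H)$ such that $K/E(H)$ is solvable and $\log|H:K|\le17(\log d)^2$. Moreover, $H$ has at most $18(\log d)^2$ non-abelian composition factors.
\end{lem}

\begin{proof}
Every normal subgroup of $H$ acts homogeneously on $V$. So $O_p(H)=1$ and the abelian normal subgroups are cyclic. By a theorem of P.~Hall \cite[(23.9)]{Aschbacher}, each $O_r(H)$ is a central product of two groups. The first is extraspecial of order $r^{1+2a_r}$, or is trivial, in which case we put $a_r=0$. The second is cyclic, dihedral, semidihedral or generalized quaternion. In particular $O_r(H)$ is generated by $2a_r+2$ elements.

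Let $k$ be the number of components of $H$. By homogeneity, an absolutely irreducible constituent of $V$ for $F^*(H)$ is faithful. It is a tensor product of faithful modules for the components and for the groups $O_r(H)$. Hence $2^k\prod_rr^{a_r}\le d$.

Let $K$ consist of the elements which normalize every component and act trivially on $O_r(H)/\Phi(O_r(H))$ whenever $a_r\ge1$. Then $E(H)\le K$ and
\[\log|H:K|\le\log k!+\sum_r16a_r^2\log r\le17(\log d)^2.\]
The group $K$ induces an $r$-group on $O_r(H)$ if $a_r\ge1$, and $\Aut(O_r(H))$ is solvable if $a_r=0$. The outer automorphism group of each component is solvable by Schreier's conjecture. So the last term of the derived series of $K$ centralizes $F(H)$ and induces inner automorphisms on $E(H)$. It therefore lies in $E(H)C_H(F^*(H))=E(H)Z(F^*(H))$, and $K/E(H)$ is solvable. The last assertion follows since $k\le\log d$.
\end{proof}

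To keep track of the non-abelian composition factors we use subgroups introduced by Wielandt \cite{Wielandt}. Call $L$ an \emph{atom} of $H$ if $L$ is a perfect subnormal subgroup of $H$ with a unique maximal normal subgroup, which we denote by $L^*$. Every proper subnormal subgroup of $L$ then lies in $L^*$. We include a proof of the basic property of atoms.

\begin{lem}\label{lem:atoms}
Let $N$ be a normal subgroup of a group $H$. Then $L\mapsto LN/N$ is a bijection from the atoms of $H$ not contained in $N$ to the atoms of $H/N$. As $L$ runs over the atoms of $H$, the groups $L/L^*$ run over the non-abelian composition factors of $H$, with multiplicities.
\end{lem}

\begin{proof}
Suppose that a group $X$ maps onto a perfect group $Q$, and call a subgroup of $X$ full if it maps onto $Q$. We claim that the intersection of two full subnormal subgroups $L_1,L_2$ is full. We use induction on $|X|$, and may assume that $L_i\le X_i$ for proper normal subgroups $X_i$ of $X$. The group $X_1\cap X_2$ contains $[X_1,X_2]$ and so is full. Induction in $X_1$ shows that $L_1\cap X_2$ is full, and then induction in $X_2$ shows that $L_1\cap L_2$ is full.

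Now let $Q=X/N$ be an atom of $H/N$. By the claim, $X$ has a unique minimal full subnormal subgroup $L$. It is perfect. Its proper normal subgroups are not full, so they map into $Q^*$. Hence $L$ is an atom. Conversely, let $L$ be an atom not contained in $N$. Then $L\cap N\le L^*$, so $LN/N$ is an atom with the same simple quotient, and no proper subnormal subgroup of $L$ maps onto it. This proves the first assertion. The second follows by induction on $|H|$.
\end{proof}

The next inequality says that a completely reducible group has few atoms, when each is weighted by the dimension of the space that it moves.

\begin{lem}\label{lem:sum}
There is an absolute constant $c_4$ such that, if $V$ is a completely reducible $\F_pH$-module, then
\[\sigma(H,V):=\sum_L(\dim[V,L])^{0.95}\le c_4(d-d^{0.95}),\]
where $L$ runs over the atoms of $H$.
\end{lem}

\begin{proof}
Choose $c_4$ so that $18(\log x)^2\le c_4(x^{0.05}-1)$ for all integers $x\ge1$. We use induction on $d$. By Lemma \ref{lem:atoms} we may assume that $V$ is faithful.

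(i) Assume that $V=V_1\oplus V_2$ for non-zero submodules $V_i$ of dimensions $d_i$. Since $x\mapsto x^{0.95}$ is subadditive,
\[\sigma(H,V)\le\sigma(H,V_1)+\sigma(H,V_2)\le c_4(d-d_1^{0.95}-d_2^{0.95})\le c_4(d-d^{0.95}).\]

(ii) Assume that $V$ is irreducible and primitive. By Lemmas \ref{lem:primitive} and \ref{lem:atoms} there are at most $c_4(d^{0.05}-1)$ atoms, and each contributes at most $d^{0.95}$.

(iii) In the remaining case $V=V_1\oplus\dots\oplus V_k$, where $k\ge2$ and $H$ permutes the summands primitively, with kernel $B$ say. By Clifford's theorem each $V_i$ is a completely reducible $B$-module. So the atoms contained in $B$ contribute at most
\[\sum_i\sigma(B,V_i)\le c_4(d-k^{0.05}d^{0.95}).\]
A primitive permutation group of degree $k$ has at most $(8/3)\log k$ composition factors \cite{GPRV}. By Lemma \ref{lem:atoms}, the other atoms therefore contribute at most $c_4(k^{0.05}-1)d^{0.95}$. Adding the two bounds gives the result.
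\end{proof}

\section{Cyclic composition factors}\label{sec:cyclic}

Let $p$ be a prime, and let $\lambda$ generate the group of $e$-th powers in $\F_p^\times$. Call a pair $(H,V)$ \emph{admissible} if $H\in\RR_e$, $V$ is a faithful irreducible $\F_pH$-module, and
\begin{equation}\label{eq:CF}
\begin{gathered}
\text{for every $p'$-element $x\in H$ and every $v\in C_V(x)$}\\
\text{there is $g\in C_H(x)$ with $vg=\lambda v$.}
\end{gathered}
\end{equation}
For $x=1$ this is the eigenvector property used by Farias e Soares \cite{Farias} and Thompson \cite{Thompson}. For $e=1$ it is the centralizer fusion condition of \cite[Section 2]{GLX}, where the argument for the next lemma can also be found.

\begin{lem}\label{lem:admissible}
If $G\in\RR_e$ and $V$ is a chief factor of $G$ of $p$-power order, then $(G/C_G(V),V)$ is admissible.
\end{lem}

\begin{proof}
Only \eqref{eq:CF} needs proof, and we may assume that $V$ is a minimal normal subgroup of $G$. Lift $x$ to a $p'$-element $y\in G$. Choose $t$ with $t\equiv1\pmod{|y|}$ and $t^e\equiv\lambda\pmod p$. Since $y$ and $v$ commute, \eqref{eq:Re} gives $g\in G$ with $(yv)^g=yv^\lambda$. Comparing $p$-parts and $p'$-parts, we get $y^g=y$ and $v^g=v^\lambda$.
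\end{proof}

Suppose that some group in $\RR_e$ has a composition factor of order $p$. Then admissible pairs exist. For the rest of the section let $(H,V)$ be one with $|H|$ minimal, and put $d=\dim V$. The group $H$ has no composition factor of order $p$. Otherwise it would have a chief factor $X$ of $p$-power order, and $(H/C_H(X),X)$ would be a smaller admissible pair.

We will bound $|H|$ from both sides. The lower bound is a covering argument.

\begin{lem}\label{lem:lower}
If $p$ is large in terms of $e$, then $|H|\ge p^{d/2}$.
\end{lem}

\begin{proof}
The order of $\lambda$ is at least $(p-1)/e$, so $\rho(|\lambda|)\ge2$ by Lemma \ref{lem:rho}. Hence there is $t$ prime to $|\lambda||H|$ with $\mu:=\lambda^{t^e}\ne\lambda$. For $g\in H$, the $\lambda$-eigenspace of $g$ lies in the $\mu$-eigenspace of $g^{t^e}$, which has the same dimension as the $\mu$-eigenspace of $g$ by \eqref{eq:Re}. So the $\lambda$-eigenspace of $g$ has dimension at most $d/2$. By \eqref{eq:CF} these spaces cover $V$, and thus $p^d\le|H|p^{d/2}$.
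\end{proof}

The class $\RR_e$ need not contain the centralizers of elements in its members. It does contain certain quotients of them, and this is how we use minimality.

\begin{lem}\label{lem:descent}
Let $r\ne p$ be a prime and let $s\ne1$ be an $r$-element of $H$. Then there is no non-zero $C_H(s)$-invariant subspace of $C_V(s)$ on which $C_H(s)$ induces an $r'$-group.
\end{lem}

\begin{proof}
Suppose that $U$ is such a subspace. We may take $U$ irreducible. Let $K$ be the group induced by $C_H(s)$ on $U$. Since $|K|<|H|$, it suffices to show that $(K,U)$ is admissible.

Let $x\in K$, and lift it to $y\in C_H(s)$ so that $|y|$ and $|x|$ have the same prime divisors. Then $y$ is an $r'$-element. Given $t$ prime to $|x|$, choose $t_1$ with $t_1\equiv t\pmod{|y|}$ and $t_1\equiv1\pmod{|s|}$. By \eqref{eq:Re} there is $g\in H$ with $(sy)^g=(sy)^{t_1^e}=sy^{t^e}$. Then $g\in C_H(s)$ and $y^g=y^{t^e}$. Thus $K\in\RR_e$.

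If $x$ is a $p'$-element and $u\in C_U(x)$, then $sy$ is a $p'$-element of $H$ fixing $u$. By \eqref{eq:CF} some element of $C_H(sy)=C_H(s)\cap C_H(y)$ sends $u$ to $\lambda u$. Its image in $K$ centralizes $x$, as required.
\end{proof}

The obstacle to a good upper bound for $|H|$ is an alternating factor of large degree $n$ which moves a space of dimension close to $n$. We now show that there is none. We need the following facts, valid for all $n$ larger than an absolute constant.
\begin{enumerate}
\item[(A)] A proper subgroup of $\Alt_n$ of index less than $\binom n2$ is a point stabilizer \cite[Theorem 5.2A]{DM}.
\item[(B)] Let $p$ be odd. The only non-trivial irreducible module over $\F_p$ of dimension less than $n(n-5)/4$, for $\Alt_n$ or its double cover, is the fully deleted permutation module $D$. It is absolutely irreducible of dimension $n-1$ or $n-2$. See James \cite[Theorem 7]{James} and, for the double cover, Wagner \cite{Wagner}.
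\end{enumerate}
We also use Mar\'oti's bound \cite[Corollary 1.1]{Maroti}: a primitive permutation group of degree $k$ which does not contain $\Alt_k$ has order less than $50k^{\sqrt k}$.

\begin{lem}\label{lem:support}
Suppose that $p$ is larger than an absolute constant. If $L$ is an atom of $H$ with $L/L^*\cong\Alt_n$ and $n\ge(\log p)^4$, then $\dim[V,L]>n^{1.1}$.
\end{lem}

\begin{proof}
Note that $n$ is large because $p$ is. Put $R=L^*$ and $Y=[V,L]\neq0$, and suppose that $\dim Y\le n^{1.1}$. By Clifford's theorem $V$ is completely reducible for the subnormal subgroups $L$ and $R$. In particular $Y$ is a direct sum of non-trivial irreducible $L$-modules.

(i) We claim that an irreducible $L$-submodule $W$ of $Y$ which is homogeneous for $R$ is isomorphic to $D$. Let bars denote images in $\GL(W)$. The kernel of $L$ on $W$ lies in $R$, so $\bar R$ is the unique maximal normal subgroup of the perfect group $\bar L$, and $\bar L/\bar R\cong\Alt_n$. By (B) it suffices to prove that $\bar L$ is quasisimple.

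Suppose that $W$ is primitive. The normal subgroup of $\bar L$ given by Lemma \ref{lem:primitive} has index less than $n!/2$, so it is not contained in $\bar R$ and equals $\bar L$. Hence $\bar L=E(\bar L)$. Some component is not contained in $\bar R$, and this component is $\bar L$.

Suppose instead that $\bar L$ permutes primitively the summands of a decomposition $W=W_1\oplus\dots\oplus W_k$, where $2\le k\le n^{1.1}$. The kernel of this action lies in $\bar R$, so the induced group is perfect of order at least $n!/2>50k^{\sqrt k}$. It is therefore $\Alt_k$. Hence $k=n$ and the kernel is $\bar R$. By homogeneity $\bar R$ is faithful on $W_1$, which has dimension at most $n^{0.1}$. Thus $\log|\bar R|\le n^{0.2}\log p\le n^{0.45}$ and
\[\log|\Aut(\bar R)|\le(\log|\bar R|)^2\le n^{0.9}<\log(n!/2).\]
So $C_{\bar L}(\bar R)$ is not contained in $\bar R$, and it equals $\bar L$. Again $\bar L$ is quasisimple, and the claim is proved.

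(ii) Next we choose an element for Lemma \ref{lem:descent}. Put $b=\lfloor2n^{0.1}\rfloor$, so that $\log|\GL_b(p)|\le4n^{0.45}$. By the prime number theorem, the product of the primes $r$ with $n/2<r\le n-2$ exceeds $2^{n/2}$. So one such prime $r$ does not divide $|\GL_b(p)|$. Since $b\ge2$, we have $r\ne p$. Let $s\in L$ be an $r$-element whose image in $L/R=\Alt_n$ is the cycle $(1,\dots,r)$, and put $C=C_H(s)$.

For $g\in C$, the subnormal subgroup $L\cap L^g$ of $L$ contains $s\notin R$, and so it equals $L$. Hence $C\le N_H(L)$, and $C$ preserves $R$ and $Y$. Let $\pi:N_H(L)\to\Aut(L/R)=\SSS_n$ be the natural map. Then
\[\pi(C)\le\langle\pi(s)\rangle\times\SSS_{n-r},\]
and $\SSS_{n-r}$ is an $r'$-group.

(iii) Assume that $Y_0=C_Y(R)$ is non-zero. By (i), $Y_0$ is a direct sum of $j$ copies of $D$, where $j\le b$. The $p'$-element $s$ has $n-r+1\ge3$ orbits on $\{1,\dots,n\}$, and the composition factors of the permutation module are $D$ and at most two trivial modules. So $U=C_{Y_0}(s)$ is non-zero, and it is $C$-invariant.

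Let $C_0=C\cap\ker\pi$. Since $[L,C_0]\le R$, the actions of $C_0$ and $L$ on $Y_0$ commute. Hence $C_0$ induces on $Y_0$ a subgroup of $\GL_j(p)$, which is an $r'$-group. Moreover, $s$ is trivial on $U$ and $C/\langle s\rangle C_0$ embeds in $\SSS_{n-r}$. So $C$ induces an $r'$-group on $U$, contrary to Lemma \ref{lem:descent}.

(iv) Assume that $C_Y(R)=0$. By (i), no homogeneous component of $Y$ for $R$ is $L$-invariant. There are at most $n^{1.1}$ such components, so by (A) the stabilizer in $L/R$ of each is a point stabilizer. Let $Y_i$ be the sum of those whose stabilizer is that of the point $i$. Then $Y=Y_1\oplus\dots\oplus Y_n$, and $N_H(L)$ permutes the summands according to $\pi$. In particular $1\le\dim Y_i\le b$.

The $r$-element $s^r$ preserves each $Y_i$, so it acts trivially on $Y$ by the choice of $r$. Therefore the fixed space $U$ of $s$ on $Y_1\oplus\dots\oplus Y_r$ has dimension $\dim Y_1$. It is non-zero and $C$-invariant, and $\GL(U)$ is an $r'$-group. This again contradicts Lemma \ref{lem:descent}.
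\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
By Lemma \ref{lem:lie} it remains to bound the prime $p$ above in terms of $e$. We may assume that $p$ is odd and large enough for Lemmas \ref{lem:lower} and \ref{lem:support}.

Let $L$ be an atom of $H$ and put $d_L=\dim[V,L]\ge1$. We claim that
\begin{equation}\label{eq:atom}
\log|L/L^*|\le c_5\,d_L^{0.95}\sqrt{\log p}
\end{equation}
for a suitable $c_5$. If $L/L^*$ is not alternating, this follows from Lemma \ref{lem:lie}. So let $L/L^*\cong\Alt_n$. Then $\log|L/L^*|\le n\log n\le c_6n^{1.045}$.

If $n\ge(\log p)^4$, then Lemma \ref{lem:support} gives $n^{1.045}<d_L^{0.95}$, and \eqref{eq:atom} holds. If $n<(\log p)^4$, let $S$ be a Sylow $2$-subgroup of $L$. By Lemma \ref{lem:solvable}(i) we have $n/4\le\log|S|\le c_3d_L$. Hence
\[n^{1.045}\le n^{0.95}\,n^{1/8}\le(4c_3d_L)^{0.95}\sqrt{\log p},\]
and \eqref{eq:atom} holds in this case too.

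Recall that $H$ has no composition factor of order $p$. Combining \eqref{eq:atom} with Lemmas \ref{lem:lower}, \ref{lem:atoms}, \ref{lem:solvable}(ii) and \ref{lem:sum}, we obtain
\[\frac d2\log p\le\log|H|=\log a(H)+\sum_L\log|L/L^*|\le c_3d+c_4c_5d\sqrt{\log p}.\]
Dividing by $d$ shows that $p$ is bounded in terms of $e$.
\end{proof}

\end{document}
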